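\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\T{{\mathbb{T}}}
\def\eps{\varepsilon}
\def\Nil{\mathrm{Nil}}
\def\Sol{\mathrm{Sol}}
\def\SL{\widetilde{\mathrm{SL}}_2}
\def\NN{\mathcal{N}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Energy-critical NLS on the Thurston geometries]{Global well-posedness of the energy-critical defocusing NLS on the Thurston geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the defocusing quintic equation
\[
(i\partial_t+\Delta)u=|u|^4u
\]
is globally well-posed in $H^1$ on the five Thurston geometries of nonconstant curvature, and on all compact quotients of $\Nil$. The proof reduces the large-data problem, on any three-manifold of bounded geometry, to two linear estimates.
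\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $M$ be a complete Riemannian three-manifold with Laplace--Beltrami operator $\Delta$. We study the energy-critical problem
\begin{equation}\label{NLS}
(i\partial_t+\Delta)u=|u|^4u,\qquad u(0)=\phi\in H^1(M),
\end{equation}
whose mass and energy are
\begin{equation}\label{cons}
\mathcal{M}(u):=\int_M|u|^2\,dx,\qquad E(u):=\frac12\int_M|\nabla u|^2\,dx+\frac16\int_M|u|^6\,dx.
\end{equation}
Large data are known to give global solutions on $\R^3$, $\mathbb{H}^3$ and $\mathbb{S}^3$. These are three of the eight model geometries of Thurston (see \cite{Sc}). The other five are $\mathbb{S}^2\times\R$, $\mathbb{H}^2\times\R$, and
\begin{equation}\label{metrics}
\begin{split}
\Nil:&\quad dx_1^2+dx_2^2+\big(dz+\tfrac b2(x_2dx_1-x_1dx_2)\big)^2,\\
\SL:&\quad y^{-2}(dx^2+dy^2)+(dz+by^{-1}dx)^2,\qquad y>0,\\
\Sol:&\quad e^{-2z}dx_1^2+e^{2z}dx_2^2+dz^2,
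\end{split}
\end{equation}
where $b>0$ is arbitrary. Our main result completes the list.

\begin{theorem}\label{Main} (Main theorem) Let $M$ be one of $\Nil$, $\SL$, $\Sol$, $\mathbb{S}^2\times\R$, $\mathbb{H}^2\times\R$, or a closed manifold which is a Riemannian quotient of $\Nil$. For every $\phi\in H^1(M)$ the problem \eqref{NLS} has exactly one global solution that belongs to $X(I)$ for all compact intervals $I$. Its mass and energy are constant in time, and $\phi\mapsto u$ is continuous from $H^1(M)$ to $X(I)$.
\end{theorem}

Here $X(I)\subseteq C(I:H^1(M))$ consists of the functions for which $e^{-it\Delta}u(t)$ has finite $2$-variation in $H^1$, see section \ref{prelim}. Constant multiples of the metrics are covered by the scaling of the equation. The two products are much easier than the other cases and are included for completeness. On $\Nil$, $\SL$, $\Sol$ and the quotients of $\Nil$ we know of no earlier well-posedness result for \eqref{NLS} in $H^1$, even for small data.

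The theorem on $\R^3$ is due to Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}, following the radial result of Bourgain \cite{Bo2}, and we use it as stated in Theorem \ref{Eucl}. The space $\mathbb{H}^3$ was treated by Ionescu--Pausader--Staffilani \cite{IPS} (see \cite{ZZZ} for higher dimensions), and $\mathbb{S}^3$ by Pausader--Tzvetkov--Wang \cite{PTW}. Large-data results are also available on flat quotients \cite{IP1,IP2,HP} and on nontrapping compact perturbations of $\R^3$ \cite{Jao}. The small-data theory on $\T^3$, on Zoll manifolds and on $\mathbb{S}^1\times\mathbb{S}^2$ was developed in \cite{HTT,He,HS}. On more general three-manifolds one has global weak solutions \cite{CLSZ} and Strichartz estimates with a loss of derivatives \cite{BGT}; for Strichartz estimates on $\Nil$ see also \cite{FV}.

When Euclidean dispersion fails, the nonlinear arguments in these works depend on the explicit form of the spectrum, both for the trilinear estimates and for the interaction of a concentrated solution with a wave of much higher frequency. The absence of a general result, even one conditional on a good linear theory, is pointed out in the introduction of \cite{PTW}. We deduce Theorem \ref{Main} from a result of this kind. Let
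\[
p:=4.01,\qquad \Pi_N:=\mathbf{1}_{[0,N]}(\sqrt{-\Delta}),\qquad K_N(t):=\big\|e^{(N^{-2}+it)\Delta}\big\|_{L^1\to L^\infty}.
\]
We say that $M$ has bounded geometry if its injectivity radius is positive and its curvature tensor is bounded together with each covariant derivative.

\begin{theorem}\label{Crit}
The conclusions of Theorem \ref{Main} hold on every three-manifold of bounded geometry with the following two properties:
\begin{align}
&\|e^{it\Delta}\Pi_Nf\|_{L^p_t([0,1]:L^{12}_x)}\lesssim N^{5/4-2/p}\|f\|_{L^2}\quad\text{ for all }N\geq1,\tag{H1}\label{H1}\\
&N_k^{-3}K_{N_k}(t_k)\to0\quad\text{ whenever }t_k\to0\text{ and }N_k^2t_k\to+\infty.\tag{H2}\label{H2}
\end{align}
\end{theorem}

Property \eqref{H1} is a single scale-invariant Strichartz estimate. On $\T^3$ and $\mathbb{S}^3$, for example, it follows from the $L^p_{t,x}$ bounds of \cite{Bo1,He}. Property \eqref{H2} says that a concentrated wave does not refocus immediately; it is a form of the extinction property of Ionescu--Pausader \cite{IP1,IP2}.

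The proof has three parts.
\begin{enumerate}
\item Stability theory. In section \ref{local} we estimate $\iint|u|^4|\nabla w|^2$ by counting the parabolic cells on which a linear wave is large. This takes the place of trilinear estimates. On short time intervals the bound is small as soon as either $u$ or $w$ is small in $L^\infty_tL^6_x$.

\item Induction on energy. In sections \ref{approx} and \ref{proofmain} we follow the smallest bubble of a large solution until it has scattered, and then remove it. This is the scheme of Bourgain \cite{Bo2}, combined with the comparison with Euclidean solutions of \cite{IPS,IP1,IP2}. Because of the first part, no profile decomposition is needed.

\item Linear estimates. In section \ref{linear} we verify \eqref{H1} and \eqref{H2}. We use a contour deformation on $\SL$, a complex dilation and the Killing fields on $\Sol$, and the circle method on the quotients of $\Nil$.
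\end{enumerate}

We make no claim about scattering, nor about compact quotients of $\mathbb{H}^3$, $\SL$ or $\Sol$.

\section{Preliminaries}\label{prelim}

In sections \ref{prelim}--\ref{proofmain}, $M$ satisfies the assumptions of Theorem \ref{Crit}, and constants may depend on $M$. We fix $r_0\in(0,1]$ smaller than a tenth of the injectivity radius, and write $F(u):=|u|^4u$ and $|Df|^2:=|f|^2+|\nabla f|^2$.

{\bf Frequency localization.} For $0<s\leq4$ and $j\in\{0,1\}$ the heat kernel satisfies
\begin{equation}\label{gauss}
|\nabla_x^jk_s(x,y)|\lesssim s^{-(3+j)/2}e^{-c\,d(x,y)^2/s},
\end{equation}
see \cite{CLY}. Volumes grow at most exponentially, so
\begin{equation}\label{bern}
\|\nabla^je^{s\Delta}\|_{L^a\to L^{a_1}}\lesssim s^{-\frac j2-\frac32(\frac1a-\frac1{a_1})},\qquad 1\leq a\leq a_1\leq\infty.
\end{equation}
In particular $K_N(t)\lesssim N^3$. We set $P_1:=e^{\Delta}$ and $P_N:=e^{\Delta/N^2}-e^{4\Delta/N^2}$ for dyadic $N\geq2$. Thus $\sum_{N\leq N_0}P_N=e^{\Delta/N_0^2}$.

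{\bf Function spaces.} For a compact interval $I$ let $\|u\|_{Z(I)}:=\|u\|_{L^{10}(I\times M)}$. Let $X(I)$ be the Banach space of all $u\in C(I:H^1)$ for which
\[
\|u\|_{X(I)}:=\|u\|_{L^\infty_tH^1}+\sup_{t_0<\dots<t_n}\Big(\sum_j\|e^{-it_j\Delta}u(t_j)-e^{-it_{j-1}\Delta}u(t_{j-1})\|_{H^1}^2\Big)^{1/2}
\]
is finite. Spaces of this type come from \cite{KoTa,HHK}, as do the next two observations.

Suppose that $\|u\|_{X(I)}\leq1$ and $0<\eta\leq1$. Start a new subinterval each time $e^{-it\Delta}u(t)$ has moved by $\eta$. This gives at most $\eta^{-2}+1$ intervals $[t_j,t_{j+1})$, and a function $u^\eta$, equal to $e^{i(t-t_j)\Delta}u(t_j)$ on each of them, with
\begin{equation}\label{step}
\|u-u^\eta\|_{L^\infty_tH^1}\leq\eta.
\end{equation}
Next let $\|u\|_*=(\int_In_t(u(t))^a\,dt)^{1/a}$, where $a>2$ and the $n_t$ are lower semicontinuous seminorms on $H^1$, possibly infinite. Then
\begin{equation}\label{transfer}
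\|u\|_*\lesssim_a\|u\|_{X(I)}\sup_{\|f\|_{H^1}\leq1}\|e^{it\Delta}f\|_*.
\end{equation}
Indeed, $u^{\eta/2}-u^\eta$ consists of $O(\eta^{-2})$ linear solutions of size $O(\eta)$, so it contributes $O(\eta^{1-2/a})$. We sum over dyadic $\eta$ and apply Fatou's lemma.

{\bf Definition of solutions.} Given $t_0\in I$ let
\[
\NN(u)(t):=\int_{t_0}^te^{i(t-s)\Delta}F(u(s))\,ds,
\]
an integral in $H^{-1}$. A solution on $I$ is a function $u\in X(I)$ with $u=e^{i(t-t_0)\Delta}u(t_0)-i\NN(u)$.

{\bf Linear estimates on the model geometries.} Theorem \ref{Main} follows from Theorem \ref{Crit} and the next proposition, whose proof occupies section \ref{linear}.

\begin{proposition}\label{Lin}
Each of the manifolds in Theorem \ref{Main} satisfies \eqref{H1} and \eqref{H2}.
\end{proposition}

{\bf Local smoothing.} A \emph{cell of size} $r\in(0,1]$ is a set $J\times B$, where $J$ is an interval of length $r^2$ and $B$ is a ball of radius $r$. For $w\in X(I)$ we define
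\[
d\mu_w:=\mathbf{1}_I(t)|Dw|^2\,dxdt,\qquad\kappa(w)^2:=\sup r^{-2}\mu_w(J\times B),
\]
with the supremum taken over cells of all sizes. Note that $\kappa(w)\leq\|w\|_{L^\infty_tH^1}$.

\begin{lemma}\label{smooth}
Assume that $\|w\|_{X(I)}\leq1$ and $R\geq1$.

(i) If $J\times B$ is a cell of size $r$ and $\Pi_{R/r}w=0$, then
\[
r^{-2}\mu_w(J\times B)\lesssim(R^{-1}+r)^{1/2}.
\]

(ii) In general, $\kappa(w)^2\lesssim R^6\|w\|_{L^\infty_tL^6_x}^2+R^{-1/2}+R^2|I|$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{smooth}]
(i) We may assume that $r\leq r_0$ and $m:=R^{-1}+r\leq1$. We claim that if $v$ is a linear solution with $\Pi_{R/r}v=0$, then
\begin{equation}\label{sm1}
r^{-2}\int_J\int_B|Dv|^2\lesssim m\|v(0)\|_{H^1}^2.
\end{equation}
Given this, \eqref{step} yields $r^{-2}\mu_w(J\times B)\lesssim\eta^{-2}m+\eta^2$, and we choose $\eta=m^{1/4}$.

The term $|v|^2$ in \eqref{sm1} is controlled by $\|v\|_{L^2}\leq R^{-1}\|v\|_{H^1}$. For the gradient, suppose first that $v$ has frequencies in $(K,2K]$, with $K\geq R/r$. Let $d$ be the distance to the center of $B$, and let $a$ be $(r^2+d^2)^{1/2}$ multiplied by a cutoff equal to $1$ for $d\leq r_0$ and to $0$ for $d\geq2r_0$. Since $\Hess(d^2/2)=g+O(d^2)$, where $g$ is the metric, we have
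\[
|\nabla a|\lesssim1,\qquad|\Delta^2a|\lesssim r^{-3},\qquad\Hess a\geq(cr^{-1}\mathbf{1}_B-C)g.
\]
We integrate over $J$ the Morawetz identity
\[
\frac{d}{dt}\,2\im\int\overline v\,\nabla a\cdot\nabla v=4\int\Hess a(\nabla v,\nabla\overline v)-\int(\Delta^2a)|v|^2
\]
and obtain $r^{-1}\int_J\int_B|\nabla v|^2\lesssim(K+r^2K^2+r^{-1})\|v(0)\|_{L^2}^2$. This gives \eqref{sm1} for such $v$.

In general we write $v=\sum v_K$, with $K=2^jR/r$, $j\geq0$, and $v_K$ as above. Take a Schwartz function $\chi\geq\mathbf{1}_{[0,1]}$ with $\widehat\chi$ supported in $[-1,1]$, and let $\chi_J(t):=\chi((t-\inf J)/r^2)$. The time frequencies of $v_K$ lie in $[-4K^2,-K^2]$. Hence $\nabla v_K$ and $\nabla v_{K'}$ are orthogonal in $L^2(\R\times B,\chi_J\,dxdt)$ when $K'\geq4K$. Applying the previous case to each $v_K$ on the translates of $J$ proves \eqref{sm1}.

(ii) Cells of size $r\geq1/R$ contribute at most $R^2|I|$. If $r<1/R$ we let $K:=R^2/r$ and write $w=e^{\Delta/K^2}w+w'$. By \eqref{bern} the first term contributes $O(r^3K^3\|w\|^2_{L^\infty_tL^6_x})$. Moreover $\|\Pi_{R/r}w'\|_{L^\infty_tH^1}\leq R^{-2}$, and part (i) applies to $(1-\Pi_{R/r})w'$.
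\end{proof}

\section{Local well-posedness and stability}\label{local}

In this section all time intervals have length at most $1$. We begin with a distributional inequality, which is the only place where \eqref{H1} enters.

\begin{lemma}\label{level}
Assume that $I\subseteq[0,1]$, $\|w\|_{X(I)}\leq1$, $N$ is dyadic, and $v=e^{it\Delta}\Pi_Nf$ with $\|f\|_{L^2}\leq1$. For $\theta\in(0,1]$ let $\Omega:=\{(t,x)\in[0,1]\times M:|v|>\theta N^{3/2}\}$. Then
\[
|\Omega|\lesssim N^{-5}\theta^{-5.5},\qquad\mu_w(\Omega)\lesssim N^{-2}\min\big(\theta^{-3.96},\,\kappa(w)^2\theta^{-5.5}\big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{level}]
Divide $[0,1]$ into intervals $J_j$ of length $N^{-2}$, and cover $M$ by balls $B$ of radius $1/N$ whose doubles have bounded overlap. Let $n_j$ be the number of balls for which $J_j\times B$ meets $\Omega$. Interior elliptic estimates give, for $a\in\{2,12\}$,
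\[
\sup_B|h|\lesssim N^{3/a}\big(\|h\|_{L^a(2B)}+N^{-2}\|\Delta h\|_{L^a(2B)}\big).
\]
We combine this with the fundamental theorem of calculus in $t$ and the equation $\partial_tv=i\Delta v$, and get
\[
\theta N^{3/2}n_j^{1/a}\lesssim N^{3/a}\sum_{l=0}^2N^2\int_{J_j}\|(N^{-2}\Delta)^lv(t)\|_{L^a}\,dt.
\]
For $a=2$ we use unitarity, and for $a=12$ we use H\"older's inequality in $t$ and \eqref{H1}. The result is
\begin{equation}\label{count}
n_j\lesssim\theta^{-2},\qquad\sum_jn_j^{1/3}\leq\sum_jn_j^{p/12}\lesssim\theta^{-p}.
\end{equation}
So $\Omega$ is covered by $O(\theta^{-p-4/3})$ cells of size $1/N$, which proves the two bounds involving $\theta^{-5.5}$.

It remains to show that $\mu_w(\Omega)\lesssim N^{-2}\theta^{-3.96}$. This is trivial for $\theta\leq1/N$, because $\mu_w$ has mass at most $1$. For $\theta>1/N$ let $R:=\theta^{-1/3}\leq N$, $w_1:=\Pi_{RN}w$ and $w_2:=w-w_1$. By Lemma \ref{smooth} (i) and \eqref{count},
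\[
N^2\mu_{w_2}(\Omega)\lesssim\sum_j\min(1,n_jR^{-1/2})\leq R^{-1/6}\sum_jn_j^{1/3}\lesssim\theta^{1/18-p}\leq\theta^{-3.96}.
\]

To treat $w_1$ we write $\Pi_K=e^{\Delta/K^2}(e^{-\Delta/K^2}\Pi_K)$. Then \eqref{H1} and \eqref{bern} show that
\[
\|De^{it\Delta}\Pi_Kh\|_{L^p_tL^{12}_x}\lesssim K^{9/4-2/p}\|h\|_{L^2}.
\]
Summing over dyadic spectral pieces and using \eqref{transfer}, we find $\|Dw_1\|_{L^p_tL^{12}_x}\lesssim(RN)^{5/4-2/p}$. The section of $\Omega$ at a time $t\in J_j$ has measure $O(n_jN^{-3})$, and $n_j^{5/6}\lesssim\theta^{-4/3}n_j^{(p-2)/(3p)}$ by \eqref{count}. H\"older's inequality now gives
\[
N^2\mu_{w_1}(\Omega)\lesssim R^{5/2-4/p}\theta^{-4/3}\Big(\sum_jn_j^{1/3}\Big)^{1-2/p}\lesssim R^{5/2-4/p}\theta^{2/3-p}\leq\theta^{-3.9}.\qedhere
\]
\end{proof}

We introduce the notation
\[
[u,w]:=\Big(\int_I\int_M|u|^4|Dw|^2\,dxdt\Big)^{1/4},\qquad\|u\|_{Y(I)}:=\sup_{\|w\|_{X(I)}\leq1}[u,w].
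\]
Observe that $\|\cdot\|_{Y(I)}$ obeys the triangle inequality.

\begin{lemma}\label{key}
There is $\delta>0$ such that, for all $u,w\in X(I)$ and $N_0\geq0$,
\begin{align}
\Big\|\sum_{N>N_0}P_Nu\Big\|_{Z}&\lesssim\|u\|_X^{3/5}\Big(\sup_{N>N_0}N^{-1/2}\|P_Nu\|_{L^\infty_{t,x}}\Big)^{2/5},\label{refined}\\
[u,w]&\lesssim\|u\|_X^{1-\delta}\|u\|_Z^{\delta}\,\|w\|_X^{1/2-\delta}\kappa(w)^\delta.\label{main}
\end{align}
In particular,
\begin{equation}\label{norms}
\|u\|_Z\lesssim\|u\|_X^{3/5}\|u\|_{L^\infty_tL^6_x}^{2/5}\lesssim\|u\|_X,\qquad\|u\|_Y\lesssim\|u\|_X^{1-\delta}\|u\|_Z^\delta.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{key}]
We may assume that $I\subseteq[0,1]$ and $\|w\|_X=1$. Let $a:=3.98$. Since $\|\Pi_K\|_{L^2\to L^\infty}\lesssim K^{3/2}$, we can integrate the bounds of Lemma \ref{level} in $\theta$. For some $c>0$ we get
\[
\|e^{it\Delta}\Pi_Kf\|_{L^6_{t,x}}\lesssim K^{2/3}\|f\|_{L^2},\qquad\|e^{it\Delta}\Pi_Kf\|_{L^a(\mu_w)}\lesssim\kappa(w)^cK^{3/2-2/a}\|f\|_{L^2}.
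\]
On the dyadic spectral piece of frequency $K$, the operator $P_N$ has $L^2$ norm $O((K/N)^2e^{-K^2/(4N^2)})$. Schur's test therefore shows that
\[
\big\|N^{1/3}P_Nu\big\|_{\ell^6_NL^6_{t,x}}\lesssim\|u\|_X,\qquad\big\|N^{2/a-1/2}P_Nu\big\|_{\ell^a_NL^a(\mu_w)}\lesssim\kappa(w)^c\|u\|_X
\]
for linear solutions $u$, even with $\ell^2$ sums. By \eqref{transfer} the displayed bounds hold for all $u\in X(I)$.

We sum in $N$ pointwise, as in \cite{Hed}. Let $\beta$ be the supremum in \eqref{refined} and $A_1(t,x):=\sup_NN^{1/3}|P_Nu|$. Then
\[
\sum_{N>N_0}|P_Nu|\leq\sum_N\min(N^{1/2}\beta,N^{-1/3}A_1)\lesssim\beta^{2/5}A_1^{3/5},
\]
and \eqref{refined} follows from the $L^6$ bound on $A_1$. With \eqref{bern} this gives the first part of \eqref{norms}.

Similarly, let $\sigma:=2/a-1/2>0$ and $A_2:=\sup_NN^\sigma|P_Nu|$. By \eqref{bern},
\[
|u|\lesssim\sum_N\min\big(N^{3/10}\|u(t)\|_{L^{10}},N^{-\sigma}A_2\big)\lesssim\|u(t)\|_{L^{10}}^{\vartheta}A_2^{1-\vartheta},\qquad\vartheta:=\frac{\sigma}{\sigma+3/10}.
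\]
We have $\vartheta/10+(1-\vartheta)/a=1/4$, and the function $\|u(t)\|_{L^{10}}$ has norm at most $\|u\|_Z$ in $L^{10}(\mu_w)$. Hence $[u,w]\lesssim\|u\|_Z^\vartheta(\kappa(w)^c\|u\|_X)^{1-\vartheta}$. This implies \eqref{main} for small $\delta$.
\end{proof}

\begin{lemma}\label{duhamel}
If $u,v\in X(I)$ then $\NN(u),\NN(v)\in X(I)$, and
\begin{equation}\label{lip}
\begin{split}
\|\NN(u)\|_X&\lesssim\|u\|_Y^4\|u\|_X,\\
\|\NN(u)-\NN(v)\|_X&\lesssim(\|u\|_Y+\|v\|_Y)^3(\|u\|_X+\|v\|_X)\|u-v\|_X.
\end{split}
\end{equation}
Moreover, for any $A,\eps>0$ there is $\eta>0$ such that, if $\|u\|_X+\|v\|_X\leq A$, then
\begin{equation}\label{weak}
|I|+\|u-v\|_{L^\infty_tL^6_x}\leq\eta\quad\Longrightarrow\quad\|\NN(u)-\NN(v)\|_X\leq\eps.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{duhamel}]
With $W:=|u|+|v|$ we have
\begin{equation}\label{pt}
|D(F(u)-F(v))|\lesssim W^2G,\qquad G:=W^2|D(u-v)|+W|u-v||Dv|.
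\end{equation}
For almost every $t$, $F(u)$ and $F(v)$ have first derivatives in $L^{10/9}$. We may therefore take their $H^1$ pairing with $e^{it\Delta}f$, where $f$ has bounded spectrum. By Cauchy--Schwarz, for any interval $J\subseteq I$,
\[
\Big\|\int_Je^{-it\Delta}(F(u)-F(v))\,dt\Big\|_{H^1}\lesssim\|W\|_{Y(I)}^2\|G\|_{L^2(J\times M)}.
\]
This gives continuity in time. Squaring and summing over a partition of $I$, we get
\[
\|\NN(u)-\NN(v)\|_X\lesssim\|W\|_Y^2\big([W,u-v]^2+[W,v][u-v,v]\big).
\]
The bounds \eqref{lip} follow. Under the assumptions of \eqref{weak}, both $\kappa(u-v)$ and $\|u-v\|_Z$ tend to $0$ with $\eta$, by Lemma \ref{smooth} (ii) and \eqref{norms}. We conclude using \eqref{main}.
\end{proof}

\begin{proposition}[Stability]\label{stab}
Assume that $I=[t_0,t_1]$, $\|\widetilde u\|_{X(I)}\leq A$, $\phi\in H^1$, and let
\[
e:=\widetilde u-e^{i(t-t_0)\Delta}\phi+i\NN(\widetilde u).
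\]
There is $\eps_0(A)>0$ with the following property. If $\|e\|_{X(I)}\leq\eps_0(A)$, then there is a solution $u$ on $I$ with $u(t_0)=\phi$ and $\|u-\widetilde u\|_{X(I)}\lesssim_A\|e\|_{X(I)}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{stab}]
Fix $\eta=\eta(A)$ small. By \eqref{norms} we can divide $I$ into $O_A(1)$ intervals $[s_j,s_{j+1}]$ on which $\|\widetilde u\|_Y\leq\eta$. On such an interval $h=u-\widetilde u$ has to solve
\[
h=e^{i(t-s_j)\Delta}(h(s_j)+e(s_j))-e-i\big(\NN(\widetilde u+h)-\NN(\widetilde u)\big),
\]
where the integrals start at $s_j$. By \eqref{lip}, the last term has Lipschitz constant at most $1/2$ on the ball $\|h\|_X\leq\eta$. If $\|h(s_j)\|_{H^1}+\|e\|_X$ is small enough, there is thus a fixed point with $\|h\|_X\lesssim\|h(s_j)\|_{H^1}+\|e\|_X$. Since $h(t_0)=-e(t_0)$, the claim follows by induction on $j$.
\end{proof}

\begin{proposition}\label{lwp}
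(i) For every $\phi\in H^1$ the problem \eqref{NLS} has a solution on some interval around $0$. Solutions are unique on any interval, and they conserve mass and energy.

(ii) If $u$ is a solution on $I$ and $\|u\|_{L^\infty_tH^1}+\|u\|_{Z(I)}\leq A$, then $\|u\|_{X(I)}\lesssim_A1$.

(iii) If $u$ is a solution on each compact subinterval of $[t_0,t_1)$ and $u\in L^{10}([t_0,t_1)\times M)$, then $u$ extends past $t_1$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{lwp}]
(i) By \eqref{norms}, the $Y$ norm of a fixed element of $X$ is small on short intervals. Uniqueness therefore follows from \eqref{lip}. Existence follows from Proposition \ref{stab} with $\widetilde u=e^{it\Delta}\phi$, together with the symmetry $u(t)\mapsto\overline{u(-t)}$. Mass is conserved because $u\in C(I:H^1)\cap C^1(I:H^{-1})$.

For the energy, let $u_\eps:=e^{\eps\Delta}u$ and $F_\eps:=e^{\eps\Delta}F(u)$. Then
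\[
\frac{d}{dt}E(u_\eps)=\re\langle F(u_\eps)-F_\eps,\,i\Delta u_\eps-iF_\eps\rangle.
\]
As $\eps\to0$, $u_\eps$ stays bounded in $X$ and $\|u-u_\eps\|_Z+\kappa(u-u_\eps)\to0$. Hence $F(u_\eps)$ and $F_\eps$ converge to $F(u)$ in $L^2_{t,x}$. By \eqref{pt} and \eqref{main}, the time integrals of $\langle\nabla F(u_\eps),\nabla u_\eps\rangle$ and of $\langle\nabla F_\eps,\nabla u_\eps\rangle=\langle\nabla F(u),\nabla u_{2\eps}\rangle$ both converge to that of $\langle\nabla F(u),\nabla u\rangle$. So $E(u)$ is constant.

(ii) Divide $I$ into intervals $J$ with $\|u\|_{Z(J)}\leq\eta$. On each of them $\|u\|_{X(J)}\leq A+C\eta^{4\delta}\|u\|_{X(J)}^{5-4\delta}$. The norm $\|u\|_{X(J)}$ depends continuously on the endpoints of $J$, by \eqref{lip}. For $\eta=\eta(A)$ small we conclude by continuity that $\|u\|_{X(J)}\leq2A$.

(iii) By (i) and (ii), $e^{-it\Delta}u(t)$ has finite $2$-variation on $[t_0,t_1)$. So it has a limit in $H^1$ at $t_1$, and we apply (i) there.
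\end{proof}

\section{Euclidean approximations}\label{approx}

We recall the main result of \cite{CKSTT}. Let $E_{\R^3}$ denote the Euclidean energy.

\begin{theorem}\label{Eucl}
For any initial datum in $\dot H^1(\R^3)$, the equation $(i\partial_s+\Delta_{\R^3})U=F(U)$ has a global solution $U\in C(\R:\dot H^1)\cap L^{10}(\R\times\R^3)$. The energy $E_{\R^3}(U)$ is conserved, and there is $\psi_+\in\dot H^1$ such that $\|U(s)-e^{is\Delta_{\R^3}}\psi_+\|_{\dot H^1}\to0$ as $s\to+\infty$.
\end{theorem}

Linear Euclidean solutions with data in $\dot H^1$ tend to $0$ in $L^6$. Consequently
\begin{equation}\label{scat}
\lim_{R\to\infty}\,\sup_{s\geq0}\|e^{is\Delta_{\R^3}}U(R)\|_{L^6(\R^3)}=0.
\end{equation}

Fix sequences $x_k\in M$ and $N_k\to\infty$. We identify $T_{x_k}M$ isometrically with $\R^3$, and set $\Psi_k(y):=\exp_{x_k}(y/N_k)$ for $|y|\leq r_0N_k$. The metrics $g_k:=N_k^2\Psi_k^*g$ are uniformly elliptic, have uniformly bounded derivatives, and converge smoothly on compact sets to the Euclidean metric. For $\psi$ supported in $\{|y|<r_0N_k\}$ we define
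\[
\mathcal{T}_k\psi:=N_k^{1/2}\psi\circ\Psi_k^{-1}.
\]
The next statement is our version of the extinction lemmas of \cite{IP1,IP2}.

\begin{lemma}\label{extinct}
If $\psi\in C_0^\infty(\R^3)$ and $T_k\to0$, then
\[
\limsup_{k\to\infty}\sup_{0\leq t\leq T_k}\|e^{it\Delta}\mathcal{T}_k\psi\|_{L^6(M)}\leq\sup_{s\geq0}\|e^{is\Delta_{\R^3}}\psi\|_{L^6(\R^3)}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{extinct}]
It suffices to consider times $t_k\in[0,T_k]$ for which $N_k^2t_k$ either is bounded or tends to infinity.

In the first case let $V_k(s,y):=\chi(y/N_k)e^{is\Delta_{\R^3}}\psi(y)$, where $\chi\in C_0^\infty(\{|y|<r_0\})$ equals $1$ near $0$. For bounded $s$ the functions $e^{is\Delta_{\R^3}}\psi$ form a bounded subset of the Schwartz class. So $(i\partial_s+\Delta_{g_k})V_k\to0$ in $H^1$, locally uniformly in $s$. After rescaling, Duhamel's formula gives
\[
\|e^{it_k\Delta}\mathcal{T}_k\psi-\mathcal{T}_kV_k(N_k^2t_k)\|_{H^1(M)}\to0,
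\]
and we use the embedding $H^1\subseteq L^6$.

In the second case fix $R\geq1$ and let $N:=RN_k$. Then
\[
\|(1-e^{\Delta/N^2})e^{it_k\Delta}\mathcal{T}_k\psi\|_{H^1}\lesssim N^{-1}\|(1-\Delta)\mathcal{T}_k\psi\|_{L^2}\lesssim_\psi R^{-1}.
\]
By interpolation with the $L^2$ bound, and by \eqref{H2},
\[
\|e^{(N^{-2}+it_k)\Delta}\mathcal{T}_k\psi\|_{L^6}\leq K_N(t_k)^{2/3}\|\mathcal{T}_k\psi\|_{L^{6/5}}\lesssim_\psi K_N(t_k)^{2/3}N_k^{-2}\to0.
\]
Since $R$ is arbitrary, $\|e^{it_k\Delta}\mathcal{T}_k\psi\|_{L^6}\to0$.
\end{proof}

\begin{lemma}\label{limit}
Let $u_k$ be solutions on $[0,T_k]$ that are uniformly bounded in $L^\infty_tH^1$. Assume that $N_k^2T_k\to\infty$ and that
\begin{equation}\label{window}
\limsup_{k\to\infty}\|u_k\|_{Z([0,RN_k^{-2}])}<\infty\qquad\text{ for every }R>0.
\end{equation}
Let $U_k(s,y):=N_k^{-1/2}u_k(N_k^{-2}s,\Psi_k(y))$. Then there is a solution $U$ as in Theorem \ref{Eucl} such that, along a subsequence and for every $s\geq0$, $U_k(s)\to U(s)$ weakly in $H^1_{\mathrm{loc}}$ and strongly in $L^5_{\mathrm{loc}}$.
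\end{lemma}

\begin{proof}[Proof of Lemma \ref{limit}]
We have $(i\partial_s+\Delta_{g_k})U_k=F(U_k)$, and $\|\nabla U_k(s)\|_{L^2}+\|U_k(s)\|_{L^6}$ is uniformly bounded. Thus $\partial_sU_k$ is bounded in $L^\infty_sH^{-1}_{\mathrm{loc}}$. By the theorems of Rellich and Arzel\`a--Ascoli, a subsequence converges in $L^5_{\mathrm{loc}}$, locally uniformly in $s$. The limit $U$ solves the Euclidean equation in the sense of distributions. It lies in $L^\infty_s\dot H^1$, and by \eqref{window} it lies in $L^{10}([0,R]\times\R^3)$ for every $R$.

Let $U'$ be the solution of Theorem \ref{Eucl} with datum $U(0)$, and let $h:=U-U'$. Then $h(0)=0$ and $(i\partial_s+\Delta_{\R^3})h\in L^2([0,R]\times\R^3)$. So $h$ is given by Duhamel's formula, and belongs to $L^{10/3}([0,R]\times\R^3)$. On any interval starting at a time where $h$ vanishes, the Euclidean Strichartz estimates give
\[
\|h\|_{L^{10/3}_{s,y}}\lesssim\big(\|U\|_{L^{10}_{s,y}}^4+\|U'\|_{L^{10}_{s,y}}^4\big)\|h\|_{L^{10/3}_{s,y}}.
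\]
Subdividing $[0,R]$, we conclude that $h=0$.
\end{proof}

\section{Proof of Theorem \ref{Crit}}\label{proofmain}

Let $L(u):=E(u)+\frac12\mathcal{M}(u)$. We call a level $L\geq0$ \emph{good} if there are $T\in(0,1]$ and $C<\infty$ such that $\|u\|_{Z(I)}\leq C$ for every solution with $L(u)\leq L$ on an interval of length $|I|\leq T$. Letting $T$ depend on the level is a device from \cite{IP1}. The level $0$ is good, and so is any level below a good one.

If all levels are good, then solutions are global by Proposition \ref{lwp} and depend continuously on the data by Proposition \ref{stab}, so the theorem holds. Suppose instead that the supremum $L_*$ of the good levels is finite. Then there are solutions $u_k$ on intervals $I_k$ with
\[
L(u_k)\leq L_*+1/k,\qquad|I_k|\to0,\qquad\|u_k\|_{Z(I_k)}\to\infty.
\]
In the rest of this section constants may depend on $L_*$.

(I) The smallest bubble. After shrinking $I_k$, we may assume that it is the union of $n_k\to\infty$ consecutive intervals, on each of which $u_k$ has $Z$ norm equal to $1$. Let $J_k$ be the shortest of them. By Proposition \ref{lwp} (ii), $\|u_k\|_{X(J_k)}\lesssim1$. By \eqref{bern},
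\[
\|e^{\Delta/N_0^2}u_k\|_{Z(J_k)}\lesssim(N_0^2|J_k|)^{1/10},
\]
and the left-hand side is at most $1/2$ for a suitable dyadic $N_0\approx|J_k|^{-1/2}$. Hence \eqref{refined} provides $N_k$, $t_k\in J_k$ and $x_k\in M$ with
\begin{equation}\label{bubble}
N_k^2|J_k|\gtrsim1,\qquad N_k^{-1/2}|P_{N_k}u_k(t_k,x_k)|\gtrsim1.
\end{equation}
In particular $N_k\to\infty$.

At least $(n_k-1)/2$ of the intervals lie on one side of $J_k$. Translating and, if necessary, reversing time, we may assume that $t_k=0$ and that $u_k$ is defined on $[0,T_k]$, where
\begin{equation}\label{large}
T_k\to0,\qquad N_k^2T_k\to\infty,\qquad\|u_k\|_{Z([0,T_k])}\to\infty.
\end{equation}
Each of the $n_k$ intervals has length $\gtrsim N_k^{-2}$, so $[0,RN_k^{-2}]$ meets only $O(1+R)$ of them. Thus \eqref{window} holds, and Lemma \ref{limit} produces a Euclidean solution $U$.

By \eqref{gauss} and H\"older's inequality, for $R\geq1$ and $k$ large,
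\[
N_k^{-1/2}|P_{N_k}u_k(0,x_k)|\lesssim\int_{|y|\leq R}|U_k(0,y)|\,dy+e^{-cR^2}\|u_k(0)\|_{L^6}.
\]
In view of \eqref{bubble}, $U(0)\neq0$. So $E_0:=E_{\R^3}(U)$ is positive.

(II) Removal of the bubble. Let $\eta\in(0,1)$ be small. By \eqref{scat} and density there are $R>0$ and $\psi\in C_0^\infty(\R^3)$ such that
\begin{equation}\label{psi}
\|U(R)-\psi\|_{\dot H^1}+\sup_{s\geq0}\|e^{is\Delta_{\R^3}}\psi\|_{L^6}\leq\eta.
\end{equation}
Let $s_k:=RN_k^{-2}$ and $\phi_k:=u_k(s_k)-\mathcal{T}_k\psi$. After rescaling, $L(u_k)-L(\phi_k)$ is an integral over the support of $\psi$. Its integrand is affine in $\nabla U_k(R)$ and of degree at most five in $U_k(R)$, and the mass terms carry a factor $N_k^{-2}$. Lemma \ref{limit} therefore gives
\[
L(u_k)-L(\phi_k)\to E_{\R^3}(U(R))-E_{\R^3}(U(R)-\psi)\geq E_0/2,
\]
provided that $\eta$ is small.

It follows that $0\leq L(\phi_k)\leq L_*-E_0/4$ for large $k$. The level $L_*-E_0/4$ is good and does not depend on $\eta$. By Proposition \ref{lwp}, the solution $v_k$ with $v_k(s_k)=\phi_k$ exists on $I_k':=[s_k,T_k]$ for large $k$. Moreover, with $z_k:=e^{i(t-s_k)\Delta}\mathcal{T}_k\psi$,
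\[
\|v_k\|_{X(I_k')}+\|v_k+z_k\|_{X(I_k')}\leq A
\]
for large $k$, where $A$ is independent of $\eta$.

(III) Conclusion. By Lemma \ref{extinct} and \eqref{psi},
\[
|I_k'|+\|z_k\|_{L^\infty(I_k':L^6)}\leq2\eta
\]
for large $k$. We apply Proposition \ref{stab} on $I_k'$, with $\widetilde u=v_k+z_k$ and $\phi=u_k(s_k)$. The error is $e=i(\NN(v_k+z_k)-\NN(v_k))$. By \eqref{weak}, its norm is at most $\eps_0(A)$ once $\eta$ is small enough. By uniqueness, $u_k$ is then bounded in $X(I_k')$, and hence in $Z(I_k')$. Together with \eqref{window}, this contradicts \eqref{large}. Theorem \ref{Crit} is proved. \qed

\section{Proof of Proposition \ref{Lin}}\label{linear}

Throughout this section we use the notation
\[
\tau:=N^{-2}+it,\qquad S:=Nt,\qquad W_N(t):=e^{(N^{-2}/2+it)\Delta},
\]
and $k_\tau$ is the kernel of $e^{\tau\Delta}$. Thus $K_N(t)=K_N(-t)=\sup|k_\tau|$. It suffices to prove \eqref{H1} for large dyadic $N$, with $e^{it\Delta}\Pi_N$ replaced by $W_N(t)$ or by $e^{\Delta/N^2}W_N(t)$.

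We will use the semiclassical dispersive estimate of Burq--G\'erard--Tzvetkov \cite{BGT}. On a closed three-manifold, for each $\varphi\in C_0^\infty(\R)$ there is $\alpha>0$ such that
\begin{equation}\label{bgt}
\|\varphi(N^{-2}\Delta)e^{it\Delta}\|_{L^1\to L^\infty}\lesssim|t|^{-3/2},\qquad N\geq1,\quad|t|\leq\alpha/N.
\end{equation}
The same bound holds on a homogeneous manifold. To see this, write the operator as a superposition of the wave operators $\cos(s\sqrt{-\Delta})$. If $\alpha$ is small, the part $|s|\geq r_0$ is a spectral multiplier which is $O(N^{-\infty})$ in the Schwartz class, so it has a bounded kernel. By finite speed of propagation, the kernel of the remaining part depends only on the metric in a small ball. All such balls are isometric to a ball in one fixed closed manifold.

The endpoint theorem of Keel--Tao \cite{KT} turns \eqref{bgt} into an $L^2_tL^6_x$ bound on intervals of length $\alpha/N$. Summing over such intervals, and over the dyadic frequencies above $N$, we get
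\begin{equation}\label{endpoint}
\|W_N(t)f\|_{L^2(J:L^6)}\lesssim(1+N|J|)^{1/2}\|f\|_{L^2}.
\end{equation}
Also, take $\varphi=1$ on $[-1,1]$ and apply \eqref{bgt} at frequency $\alpha/t$. Estimating the higher frequencies by \eqref{bern} and the spectral theorem, we find
\begin{equation}\label{short}
K_N(t)\lesssim t^{-3/2}+N^3e^{-c/S^2},\qquad0<t\leq\alpha.
\end{equation}
Finally, $L^p_tL^{12}_x$ is obtained by interpolating $L^\infty_tL^\infty_x$, $L^\infty_tL^2_x$ and $L^2_tL^6_x$ with the weights
\begin{equation}\label{weights}
\vartheta_1=\frac56-\frac4{3p},\qquad\vartheta_2=\frac16-\frac2{3p},\qquad\vartheta_3=\frac2p.
\end{equation}
We have $3\vartheta_1/2=5/4-2/p$. Since $p>4$, we also have $\vartheta_2>0$ and $\vartheta_3<\vartheta_1$.

\begin{lemma}\label{reduce}
Assume that $M$ is homogeneous and that, for every $\eps\in(0,1)$,
\begin{equation}\label{K}
K_N(t)\lesssim_\eps N^3S^{\eps-1},\qquad1/N\leq t\leq1.
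\end{equation}
Then \eqref{H1} holds, and \eqref{H2} need only be checked when $N_kt_k$ has a limit in $(0,\infty)$. In particular, \eqref{H1} and \eqref{H2} both hold if
\begin{equation}\label{Klog}
K_N(t)\lesssim N^2\log(2N),\qquad1/N\leq t\leq1.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{reduce}]
We take a Whitney decomposition of $[0,1]^2$ relative to the diagonal, stopped at scale $1/N$. It consists of squares $J\times J'$ of side $2^j/N$, $j\geq0$, with $\mathrm{dist}(J,J')\approx2^j/N$ when $j\geq1$. For each $j$, an interval occurs in $O(1)$ squares. The operator
\[
G\mapsto\mathbf{1}_J(t)\int_{J'}W_N(t)W_N(t')^*G(t')\,dt'
\]
maps $L^1_tL^1_x$ to $L^\infty_tL^\infty_x$ with norm $O(N^32^{j(\eps-1)})$. It maps $L^1_tL^2_x$ to $L^\infty_tL^2_x$ with norm at most $1$, and by \eqref{endpoint} it maps $L^2_tL^{6/5}_x$ to $L^2_tL^6_x$ with norm $O(2^j)$. Its norm from $L^{p'}_tL^{12/11}_x$ to $L^p_tL^{12}_x$ is therefore
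\[
O\big(N^{3\vartheta_1}2^{j(\vartheta_3-(1-\eps)\vartheta_1)}\big).
\]
Since $p'\leq p$, the sum over all squares of a given size obeys the same bound. For small $\eps$ we can sum in $j$, and \eqref{H1} follows by the $TT^*$ argument.

Property \eqref{H2} follows from \eqref{short} when $N_kt_k\to0$, and from \eqref{K} when $N_kt_k\to\infty$. Clearly \eqref{Klog} implies \eqref{K}. It also settles the remaining case, because $K_N(t)$ is nondecreasing in $N$ and $\max(N_k,1/t_k)\approx N_k$ in that case.
\end{proof}

\subsection{The products and $\Nil$}
On $\mathbb{S}^2\times\R$ and $\mathbb{H}^2\times\R$ the kernel $k_\tau$ is a product. The two-dimensional factor is $O(N^2)$ and the one-dimensional factor is $O(t^{-1/2})$. So $K_N(t)\lesssim N^2t^{-1/2}$, which gives \eqref{K} and \eqref{H2}.

On $\Nil$, the Fourier transform in $z$ and Mehler's formula show (compare \cite{Ga}) that the kernel issued from the origin is
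\begin{equation}\label{mehler}
k_\tau(x,z)=\frac1{8\pi^2}\int_\R e^{i\xi z-\tau\xi^2}\frac{b\xi}{\sinh(b\xi\tau)}\exp\Big(-\frac{b\xi\coth(b\xi\tau)}{4}|x|^2\Big)\,d\xi.
\end{equation}
Elementary identities give
\begin{equation}\label{sinh}
\begin{split}
|\sinh(b\xi\tau)|^2&=\sinh^2(b\xi/N^2)+\sin^2(b\xi t),\\
\re\big(b\xi\coth(b\xi\tau)\big)&\geq b^2\xi^2N^{-2}|\sinh(b\xi\tau)|^{-2}.
\end{split}
\end{equation}
Therefore
\[
K_N(t)\lesssim\int_\R e^{-\xi^2/N^2}(1+|\xi|/N)\min\Big(N^2,\frac N{|\sin(b\xi t)|}\Big)\,d\xi.
\]
The integral of the minimum over one period is $O(Nt^{-1}\log(2N))$. For $t\geq1/N$ an interval of length $N$ meets $O(Nt)$ periods. This proves \eqref{Klog}.

\subsection{The space $\SL$}
Here $\Delta=(y\partial_x-b\partial_z)^2+y^2\partial_y^2+\partial_z^2$. The Fourier transform in $z$ turns $\Delta$ into $D_{b\xi}-(1+b^2)\xi^2$, where $D_B:=y^2(\partial_x^2+\partial_y^2)-2iBy\partial_x$ is the Maass Laplacian. For real $B$ and $\tau>0$, the kernel of $e^{\tau D_B}$ between two points at hyperbolic distance $r$ is
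\[
e^{iB\vartheta}\,\frac{2e^{-\tau/4}}{(4\pi\tau)^{3/2}}\int_0^\infty e^{-\rho^2/\tau}\frac{2\rho}{\sinh\rho}\cosh(2B\sigma)\,d\sigma,\qquad\cosh\rho=\cosh\frac r2\,\cosh\sigma,
\]
where the real angle $\vartheta$ depends only on the two points. This is the formula of \cite{IM} (see also \cite{SS,Bon}), written with $\sigma$ in place of $2\rho$ as the variable of integration.

The inverse Fourier transform in $\xi$ is a Gaussian integral. Let $\gamma:=b^2/(1+b^2)<1$. We find that $k_\tau$ is a constant multiple of $\tau^{-2}e^{-\tau/4}(A(\zeta)+A(-\zeta))$, where $\zeta\in\R$ depends only on the two points of $\SL$, and
\[
A(\zeta):=\int_0^\infty e^{-\Phi(\sigma)/\tau}\frac\rho{\sinh\rho}\,d\sigma,\qquad\Phi(\sigma):=\rho^2-\gamma(\sigma+i\zeta)^2.
\]
Since $\Phi=(1-\gamma)\sigma^2+O_{r,\zeta}(1+\sigma)$, this identity extends analytically to $\re\tau>0$. From now on $\tau=N^{-2}+it$ with $1/N\leq t\leq1$, so that $|\tau|\approx t$ and $S\geq1$.

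If $\re\sigma>0$ then $\cosh(r/2)\cosh\sigma\notin[-1,1]$. So $\rho$ extends holomorphically to this half-plane, with $\re\rho>0$. Writing $\sigma=\sigma_1+i\sigma_2$ and $\rho=\rho_1+i\rho_2$, we have
\begin{align*}
\cosh\rho_1\cos\rho_2&=\cosh(r/2)\cosh\sigma_1\cos\sigma_2,\\
\sinh\rho_1\sin\rho_2&=\cosh(r/2)\sinh\sigma_1\sin\sigma_2.
\end{align*}
These equations force $\rho_1\geq\sigma_1$ and $\cos(\rho_2-\sigma_2)>0$. By continuity $|\rho_2-\sigma_2|<\pi/2$, and then the second equation shows that $\rho_2\geq0$ when $\sigma_2\geq0$.

Let
\[
\epsilon:=\frac t{1+|\zeta|},\qquad h:=\frac{\gamma\max(\zeta,0)+2}{1-\gamma}.
\]
We move the contour to the broken line through $0$, $\epsilon$, $\epsilon+ih$ and $\infty+ih$. This is allowed because $\re(\Phi/\tau)$ grows quadratically as $\sigma_1\to\infty$ with $\sigma_2$ bounded. On the new contour,
\[
\im\Phi=2\rho_1\rho_2-2\gamma\sigma_1(\sigma_2+\zeta),\qquad\re\Phi\geq\gamma(\sigma_2+\zeta)^2-(\sigma_2+\pi/2)^2.
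\]
On the first two segments $\im\Phi\geq-Ct$, by the choice of $\epsilon$. On the last one $\im\Phi\geq2\sigma_1((1-\gamma)h-\gamma\zeta-\pi/2)\geq0$. The lower bound for $\re\Phi$ is concave in $\sigma_2$, and it is at least $c\zeta^2-C$ at both $\sigma_2=0$ and $\sigma_2=h$. (For $\zeta\geq0$ its value at $h$ is $\gamma\zeta^2/(1-\gamma)+O(1+\zeta)$.) Hence, on the whole contour,
\[
|e^{-\Phi/\tau}|=\exp\Big(-\frac{N^{-2}\re\Phi+t\im\Phi}{|\tau|^2}\Big)\lesssim e^{-c\zeta^2/S^2}.
\]

It remains to integrate the amplitude $\rho/\sinh\rho$, which is at most $1$ on the real segment. On the horizontal half-line we use $|\sinh\rho|\geq\sinh\rho_1$ to bound it by $(\sigma_1+h+2)/\sinh\sigma_1$. On the vertical segment it is at most $1+(h+2)/|\sinh\rho|$. There we use the identity
\[
\sinh^2\rho=\cosh^2(r/2)\sinh(\sigma+i\beta)\sinh(\sigma-i\beta),\qquad\cos\beta=1/\cosh(r/2),
\]
which shows that the integral of $1/|\sinh\rho|$ over a piece of unit length is $O(\log(2/\epsilon))$. Altogether
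\[
|k_\tau|\lesssim t^{-2}(1+|\zeta|)^2\log\Big(\frac{2+2|\zeta|}t\Big)e^{-c\zeta^2/S^2}\lesssim t^{-2}S^2\log(2N).
\]
This is \eqref{Klog}.

\subsection{The space $\Sol$}
The volume form is $dx_1dx_2dz$ and $\Delta=e^{2z}\partial_{x_1}^2+e^{-2z}\partial_{x_2}^2+\partial_z^2$. The kernel issued from the origin is
\begin{equation}\label{solker}
k_\tau(x,z)=\frac1{4\pi^2}\int_{\R^2}e^{ix\cdot\xi}m_\xi(z,0)\,d\xi.
\end{equation}
Here $m_\xi(z,z')$ is the kernel of $e^{-\tau H_\xi}$ on $\R$, and
\[
H_\xi:=-\partial_z^2+V_\xi,\qquad V_\xi(z):=\xi_1^2e^{2z}+\xi_2^2e^{-2z}.
\]
We will rotate $\xi$ into the complex domain, in the spirit of the dilation analyticity of \cite{AC}.

\begin{lemma}\label{fiber}
Let $t>0$, $N\geq1$ and $\xi\in\R^2$ with $\xi_1\xi_2\neq0$. The function $\zeta\mapsto m_{e^\zeta\xi}(z,0)$ extends holomorphically to a neighborhood of the strip $-1/2\leq\im\zeta\leq0$. For $0\leq\theta\leq1/2$ and every $n$,
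\begin{equation}\label{f1}
|m_{e^{-i\theta}\xi}(z,0)|\lesssim_nN(1+|\xi|/N)^{-n}e^{-2t\theta|\xi_1\xi_2|}.
\end{equation}
In addition,
\begin{equation}\label{f2}
|(\xi_1\partial_{\xi_1}-\xi_2\partial_{\xi_2})m_\xi(z,0)|\lesssim N^2.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{fiber}]
Let $H:=-\partial_z^2+e^{2\zeta}V_\xi$, $s:=1/(4N^2)$ and $\tau':=2s+it$. We factor
\[
e^{-\tau H}=e^{-sH}e^{-\tau'H}e^{-sH}.
\]
Near the strip, the numbers $e^{2\zeta}$, $\tau'$ and $\tau'e^{2\zeta}$ have positive real parts. So $sH$ and $\tau'H$ are defined by closed sectorial forms with a fixed domain, and their exponentials are holomorphic in $\zeta$ \cite[Chapter IX]{Ka}. Take $\zeta=-i\theta$. Since $V_\xi\geq2|\xi_1\xi_2|$, the real part of the form of $\tau'H$ is at least $2t|\xi_1\xi_2|\sin2\theta$. Therefore
\[
\|e^{-\tau'H}\|_{L^2\to L^2}\leq e^{-2t\theta|\xi_1\xi_2|}.
\]

By the Feynman--Kac formula, the kernel $\mathfrak{h}(z,z')$ of $e^{-sH}$ is symmetric, is holomorphic in $\zeta$, and for $\zeta=-i\theta$ is dominated by the heat kernel of $-\partial_z^2+V_\xi/2$. Let $\beta$ be the Brownian bridge of duration $2s$. Since $V_\xi(z+z')\geq e^{-2|z'|}V_\xi(z)$, and $\max|\beta|$ has Gaussian tails,
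\[
\|\mathfrak{h}(z,\cdot)\|_{L^2}^2\lesssim N\,\mathbb{E}\exp\big(-sV_\xi(z)e^{-2\max|\beta|}\big)\lesssim_nN(1+sV_\xi(z))^{-n}.
\]
As $V_\xi(0)=|\xi|^2$, this proves \eqref{f1} and the holomorphy.

For \eqref{f2} we observe that $m_{(e^v\xi_1,e^{-v}\xi_2)}(z,z')=m_\xi(z+v,z'+v)$. So we have to bound $(\partial_z+\partial_{z'})m_\xi$. Integrating by parts and using $V_\xi''=4V_\xi$, we get
\[
\|f''\|_{L^2}^2\leq\|H_\xi f\|_{L^2}^2+4\langle H_\xi f,f\rangle.
\]
Hence $\|\partial_z^je^{-sH_\xi}\|_{L^2\to L^\infty}\lesssim N^{1/2+j}$ for $j\in\{0,1\}$, and the factorization gives \eqref{f2}.
\end{proof}

{\bf Proof of \eqref{K}.} We insert in \eqref{solker} a smooth dyadic partition of unity in $\xi_1$ and $\xi_2$, and treat the four quadrants separately. For $\lambda=(\lambda_1,\lambda_2)\in(2^{\Z})^2$ let $k^\lambda$ be a piece on which $|\xi_j|\approx\lambda_jN$. By \eqref{f1},
\begin{equation}\label{s0}
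|k^\lambda|\lesssim_nN^3\lambda_1\lambda_2(1+\lambda_1+\lambda_2)^{-n}.
\end{equation}
Let $\ell:=\lambda_1|x_1|+\lambda_2|x_2|$. We claim that, for all $t>0$ and a small constant $c_0>0$,
\begin{align}
|k^\lambda|&\lesssim N^2/S&&\text{if }\ell\leq c_0\lambda_1\lambda_2S,\label{s1}\\
|k^\lambda|&\lesssim N^3\lambda_1\lambda_2\big(\ell^{-1}\log(2+\ell)+N^{-1}\big)&&\text{if }\ell>0.\label{s2}
\end{align}
We use the coordinates $\xi=(\pm N\lambda_1e^{u+v},\pm N\lambda_2e^{u-v})$. Then $d\xi=2N^2\lambda_1\lambda_2e^{2u}\,dudv$, and the cutoff is a fixed function in $C_0^\infty(\R^2_{u,v})$.

To prove \eqref{s1}, fix $v$, and let $G(u):=e^{ix\cdot\xi}m_\xi(z,0)$ and $\Lambda:=N\lambda_1\lambda_2S$. At the point $u-i\theta$ the exponential factor is at most $e^{C\theta N\ell}$. If $c_0$ is small, \eqref{f1} gives $|G(u-i\theta)|\lesssim Ne^{-c\theta\Lambda}$. Let $G_1(u)$ be the integral of $G$ from $u-i/2$ to $u$. Then
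\[
G(u)=G_1'(u)+G(u-i/2),\qquad|G_1(u)|+|G(u-i/2)|\lesssim N/\Lambda.
\]
One integration by parts in $u$ yields \eqref{s1}.

To prove \eqref{s2}, fix $u$. By Lemma \ref{fiber} the amplitude is $O(N)$ and its derivative in $v$ is $O(N^2)$. The phase has the form $\varphi(v)=a_1e^v+a_2e^{-v}$. It satisfies $|\varphi'|+|\varphi''|\approx N\ell$, and $\varphi''$ has at most one zero. So the set $\{|\varphi'|\leq\nu N\}$ has measure $O(\nu/\ell)$ for every $\nu>0$. The region $|\varphi'|\leq N$ thus contributes $O(N/\ell)$ to the integral in $v$. On its complement we integrate by parts, and obtain the bound
\[
C+CN^2\int_{|\varphi'|>N}\frac{dv}{|\varphi'|}\lesssim1+\frac{N\log(2+\ell)}\ell.
\]
This proves \eqref{s2}.

Now let $1\leq S\leq N$. By \eqref{s0}, the pieces for which some $\lambda_j$ lies outside $[S^{-1},S^\eps]$ add up to $O_\eps(N^3/S)$. There are $O(\log^2(2S))$ other pieces. Each of them is $O_\eps(N^3S^{2\eps-1})$, by \eqref{s1} if $\ell\leq c_0\lambda_1\lambda_2S$ and by \eqref{s2} otherwise. Since $\eps$ is arbitrary, \eqref{K} follows.

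{\bf Proof of \eqref{H2}.} By Lemma \ref{reduce}, we may consider a sequence along which $N\to\infty$ and $S$ has a limit in $(0,\infty)$. We have to show that $N^{-3}k_\tau(a)\to0$ for any sequence of points $a=(a_1,a_2,a_3)$. We omit the index of the sequence and pass to subsequences freely.

If $a\to0$, then for each fixed $\lambda$ the bound \eqref{s1} eventually applies. The claim follows from \eqref{s0} and dominated convergence.

Suppose now that $a$ stays away from $0$. The vector fields $\partial_{x_1}$, $\partial_{x_2}$ and $T:=\partial_z+x_1\partial_{x_1}-x_2\partial_{x_2}$ are Killing fields. The two-point kernel of $e^{\tau\Delta}$ is invariant under isometries, so the square of a Killing field has the same effect on either of its two variables. The same is true of $\Delta$. At the origin, the operators $\partial_{x_1}^2+\partial_{x_2}^2+T^2$ and $\Delta$ coincide. Consequently
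\begin{equation}\label{killing}
(\partial_{x_1}^2+\partial_{x_2}^2+T^2-\Delta)k_\tau(x,z)=0.
\end{equation}

Let
\[
G(y):=N^{-3}k_\tau\big(a_1+e^{a_3}y_1/N,\,a_2+e^{-a_3}y_2/N,\,a_3+y_3/N\big).
\]
By \eqref{bern} and unitarity, these functions are bounded in $L^2(\R^3)$ and in $C^1_{\mathrm{loc}}$. So they converge locally uniformly to some $G_\infty\in L^2(\R^3)$. With $\alpha_1:=a_1e^{-a_3}$ and $\alpha_2:=-a_2e^{a_3}$, equation \eqref{killing} becomes $q(\partial_y)G=\mathcal{E}G$, where
\[
q(\eta):=(e^{-2a_3}-1)\eta_1^2+(e^{2a_3}-1)\eta_2^2+(\eta_3+\alpha_1\eta_1+\alpha_2\eta_2)^2-\eta_3^2.
\]
Here $\mathcal{E}$ is a differential operator whose coefficients are $O((1+|\alpha_1|+|\alpha_2|)/N)$ in $C^\infty_{\mathrm{loc}}$.

The coefficient of $\eta_j\eta_3$ in $q$ is $2\alpha_j$, and $q\to0$ would force $a\to0$. Hence $\|q\|\gtrsim1+|\alpha_1|+|\alpha_2|$. We divide by $\|q\|$ and pass to the limit, which gives $q_\infty(\partial_y)G_\infty=0$ for a nonzero real quadratic form $q_\infty$. The $L^2$ function $\widehat{G_\infty}$ is then supported in a set of measure zero. So $G_\infty=0$, and $N^{-3}k_\tau(a)=G(0)\to0$.

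\subsection{Compact quotients of $\Nil$}
By \cite{Au}, such a quotient is finitely covered by $\Gamma\backslash\Nil$, where $\Gamma$ is a lattice of left translations. Properties \eqref{H1} and \eqref{H2} pass to finite quotients, so we may assume that $M=\Gamma\backslash\Nil$. The group $\Gamma$ meets the $z$-axis in $\ell_0\Z$ for some $\ell_0>0$, and it projects onto a lattice in the $x$-plane.

{\bf The kernel.} We sum \eqref{mehler} over $\Gamma$. Poisson summation in $z$ replaces the integral by a sum over $\xi\in(2\pi/\ell_0)\Z$. The term $\xi=0$ is the heat kernel of a flat two-dimensional torus, and is $O(N^2)$. For $\xi\neq0$, \eqref{sinh} shows that the moduli of the Gaussians, summed over the planar lattice, give $O(1+N^2\xi^{-2}|\sinh(b\xi\tau)|^2)$. Let $\omega:=2b/\ell_0$, and let $\|\cdot\|$ denote the distance to $\Z$. We obtain
\begin{equation}\label{nilsum}
K_N(t)\lesssim N^2\log(2N)+\sum_{j\geq1}e^{-cj^2}N\sum_{1\leq n\leq jN}\min\big(N,\|n\omega t\|^{-1}\big).
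\end{equation}

Let $1\leq Q\leq N$. We claim that
\begin{equation}\label{minor}
K_N(t)\lesssim\frac{N^3\log(2Q)}Q\qquad\text{ if }\|q\omega t\|>\frac Q{N^2}\text{ for all }1\leq q\leq Q.
\end{equation}
Indeed, Dirichlet's lemma gives a reduced fraction $a/q$ with $Q<q\leq N^2/Q$ and $|\omega t-a/q|\leq q^{-2}$. When $n$ runs over $l\leq q/2+1$ consecutive integers, the points $n\omega t$ are $1/(2q)$-separated modulo $1$. Such a block therefore contributes $O(N+q\log(2+Nl/q))$ to the inner sum in \eqref{nilsum}. If $q\leq jN$, the inner sum is thus $O(jN^2/q+jN\log(2N))$. If $q>jN$, it is $O(N+q\log(2+jN^2/q))$. In both cases it is $O(jN^2Q^{-1}\log(2Q))$, which proves \eqref{minor}.

If $t\to0$ and $N^2t\to\infty$, the condition in \eqref{minor} eventually holds for each fixed $Q$. This gives \eqref{H2}.

{\bf The level sets.} We follow the circle method argument of Bourgain \cite{Bo1}; see also \cite{IP2,KV}. Fix a small $\eps>0$ and let $N$ be large. Let $v:=W_N(t)f$ with $\|f\|_{L^2}=1$, and let $\Omega:=\{|v|>\theta N^{3/2}\}\subseteq[0,1]\times M$. We will show that
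\begin{equation}\label{nillevel}
|\Omega|\lesssim_\eps N^{-5}\theta^{-4-7\eps},\qquad N^{\eps-1/2}\leq\theta\leq1.
\end{equation}

Set $Q:=C_0\theta^{-2-\eps}$, where $C_0=C_0(\eps)$ is large. Then $Q=o(N)$. Take $\varphi\in C_0^\infty((-2,2))$ with $\mathbf{1}_{[-1,1]}\leq\varphi\leq1$, and define
\[
\chi(s):=\sum_{q\leq Q}\ \sum_{a\in\Z,\,(a,q)=1}\varphi\Big(\frac{qN^2}Q\Big(s-\frac aq\Big)\Big)=\sum_{n\in\Z}c_ne^{2\pi ins}.
\]
The bumps have disjoint supports, so $0\leq\chi\leq1$. The mean of $\chi$ satisfies $c_0\lesssim Q^2/N^2$, so $c_0\leq1/2$. Let $d_Q(n)$ be the number of positive divisors of $n$ not exceeding $Q$. The Ramanujan sum modulo $q$ at $n$ is bounded by $(q,n)$, and hence
\[
|c_n|\lesssim N^{-2}Q\log(2Q)\,d_Q(n)\,(1+|n|/N^2)^{-2},\qquad n\neq0.
\]
For any integer $B\geq1$, the divisor bound gives
\[
\sum_{0<|n|\leq R}d_Q(n)^B\leq\sum_{q_1,\dots,q_B\leq Q}\frac{2R}{\mathrm{lcm}(q_1,\dots,q_B)}\lesssim_BRQ.
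\]
Write $\chi=c_0+\chi_1+\chi_2$, where $\chi_1$ collects the frequencies $n\neq0$ with $d_Q(n)\leq Q^\eps$. The Fourier coefficients of $\chi_1$ are $O_\eps(N^{-2}Q^{1+2\eps})$. Choosing $B$ large, we also see that $\|\chi_2\|_{L^\infty}\lesssim_\eps Q^{-1}$.

Let $G:=\mathbf{1}_\Omega\,v/|v|$. For a $1$-periodic function $h$ let
\[
\mathcal{B}[h]:=\int_0^1\!\!\int_0^1h(\omega(t-t'))\,\langle W_N(t')^*G(t'),W_N(t)^*G(t)\rangle\,dt'dt.
\]
By duality $\theta^2N^3|\Omega|^2\leq\mathcal{B}[1]$. Moreover
\[
(1-c_0)\mathcal{B}[1]=\mathcal{B}[\chi_1]+\mathcal{B}[\chi_2+1-\chi].
\]
We estimate the first term by Bessel's inequality in time. For the second we use \eqref{minor}, the bound on $\chi_2$, and $K_N\lesssim N^3$. This gives
\[
\theta^2N^3|\Omega|^2\lesssim_\eps N^{-2}Q^{1+2\eps}|\Omega|+N^3Q^{-1}\log(2Q)|\Omega|^2.
\]
For $C_0$ large the last term is absorbed by the left-hand side, and \eqref{nillevel} follows.

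Finally, write $v=v_1+v_2$, where $v_1$ is the restriction of $v$ to $\{|v|>N^{1+\eps}\}$. If $4+7\eps<p$, then \eqref{nillevel} and the bound $|v|\lesssim N^{3/2}$ imply $\|v_1\|_{L^p_{t,x}}\lesssim N^{3/2-5/p}$. By \eqref{bern},
\[
\|e^{\Delta/N^2}v_1\|_{L^p_tL^{12}_x}\lesssim N^{5/4-2/p}.
\]
For $v_2$ we use H\"older's inequality with the weights \eqref{weights}, together with \eqref{endpoint}. If $\eps$ is small enough,
\[
\|e^{\Delta/N^2}v_2\|_{L^p_tL^{12}_x}\leq\|v_2\|_{L^p_tL^{12}_x}\lesssim N^{(1+\eps)\vartheta_1+\vartheta_3/2}\leq N^{3\vartheta_1/2}=N^{5/4-2/p}.
\]
This proves \eqref{H1}, and completes the proof of Proposition \ref{Lin}. \qed

\end{document}
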